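\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[text={6.5in,9.0in},centering,letterpaper]{geometry}

\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\cala{\mathcal{A}}
\def\caln{\mathcal{N}}
\def\calu{\mathcal{U}}
\def\frg{\mathfrak{g}}
\def\frt{\mathfrak{t}}
\def\cs{\mathbin{\#}}
\def\co{\colon\thinspace}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\begin{document}
\title{Bridge index and topological concordance of torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The torus knot $T(p,q)$, with $p<q$, has bridge index and braid index $p$. Using torsion in knot Floer homology, Juh\'asz-Miller-Zemke proved that no knot in its smooth concordance class has fewer bridges.

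We prove the same statement for topological, locally flat concordance. More strongly, the group of a knot in the topological concordance class of $T(p,q)$ cannot be generated by fewer than $p$ meridians. It follows that torus knots also minimize braid index and crossing number in these classes. The main step is to show that every finite dimensional unitary representation of a torus knot group extends over the exterior of every locally flat concordance.
\end{abstract}

\maketitle

\section{Introduction}

Several papers~\cite{FK,HLP,JMZ,KM} have used knot Floer homology to find knots that are the simplest members of their smooth concordance classes. The basic case is that of torus knots. Feller-Krcatovich~\cite{FK} showed that most of them minimize the braid index. Juh\'asz-Miller-Zemke~\cite[Corollary 1.10]{JMZ} then showed that all of them minimize the bridge index, by comparing their torsion order with a concordance invariant from~\cite{DHST}.

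These arguments do not apply to locally flat concordances, and extremal properties of torus knots can fail in that category. For instance, the topological four-genus of a torus knot is usually smaller than the smooth one~\cite{BFLL,Ru}. To our knowledge, it has been open whether a torus knot can be topologically concordant to a knot of smaller bridge index or braid index. We will show that it cannot.

All concordances and four-manifolds in this paper are topological, and all concordances are locally flat. The {\it meridional rank} of a knot is the least number of conjugates of a meridian that generate its group. It is at most the bridge index, which in turn is at most the braid index. For $2\le p<q$, Rost-Zieschang~\cite{RZ} proved that $T(p,q)$ has meridional rank $p$.

\begin{theorem}\label{thm:main}
If $2\le p<q$ and the knot $J$ is topologically concordant to $T(p,q)$, then the meridional rank of $J$ is at least $p$.
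\end{theorem}

\noindent The Floer theoretic bounds start from a bridge or braid presentation, so they do not give this statement even for smooth concordances. Section~\ref{sec:links} extends it to torus links.

\begin{corollary}\label{cor:min}
Each torus knot has the least bridge index, braid index, and crossing number in its topological concordance class.
\end{corollary}

A theorem of Gerstenhaber-Rothaus~\cite{GR} implies that unitary representations of the group of the simpler end of a ribbon concordance extend over the exterior of the concordance; this was used by Gordon~\cite{Go}. For torus knots, Daemi-Scaduto~\cite{DS} used instantons to extend traceless $SU(2)$ representations over arbitrary smooth concordances, and Imori~\cite{Im} did the same for all $SU(2)$ representations. The next theorem removes the restrictions on rank and smoothness.

\begin{theorem}\label{thm:conc}
Let $E_C$ be the exterior of a topological concordance from a torus knot $K$ to another knot. For every $r$, each representation $\pi_1(S^3\setminus K)\to U(r)$ extends to $\pi_1(E_C)$. In particular, $\pi_1(S^3\setminus K)\to\pi_1(E_C)$ is injective.
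\end{theorem}

Both theorems follow, by Dehn surgery, from a result about closed three-manifolds.

\begin{theorem}\label{thm:cob}
Let $Y$ be a connected sum of lens spaces and copies of $S^1\times S^2$, and let $W$ be a topological integral homology cobordism from $Y$ to a three-manifold $Y'$. Then every representation $\pi_1(Y)\to U(r)$ extends to $\pi_1(W)$.
\end{theorem}

Here is the idea of the proof. To extend a representation is to solve a system of equations in $U(r)$. For a ribbon cobordism there are as many equations as unknowns, and a degree argument applies. In general there are too many equations. However, on the double of $W$, the error of an approximate solution is, to leading order, a cocycle on which the intersection form vanishes. We can therefore discard the equations in a negative definite set of directions without creating new solutions nearby. The remaining system is square, and its degree can be computed at a diagonal representation.

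This is a finite dimensional form of the fact that an anti-self-dual connection of charge zero is flat, which underlies the invariant of Furuta-Ohta~\cite{FO}. Obstruction spaces are halved in a similar way in the work of Borisov-Joyce~\cite{BJ} and Oh-Thomas~\cite{OT} on Calabi-Yau fourfolds. The use of complex reflections to bound meridional rank appears in work of Cornwell~\cite{Co}.

\begin{example}\label{ex:45}
A knot that is topologically concordant to $T(4,5)$ has at least $4$ bridges and at least $15$ crossings. The Alexander polynomial cannot give the first bound, since every Alexander polynomial is that of a knot with at most three bridges~\cite{Fu}. Appendix~\ref{app:ex} gives a representation that proves it.
\end{example}

\section{A brief review of twisted intersection forms}\label{sec:review}

A {\it local system} will mean a real local system of finite rank with a parallel inner product. Let $V$ be one on a compact oriented four-manifold $M$. Poincar\'e duality identifies $H^i(M,\partial M;V)$ with the dual of $H^{4-i}(M;V)$. The cup product gives a symmetric form on $H^2(M,\partial M;V)$, and its radical is the kernel of the map to $H^2(M;V)$. We write $b^\pm(V)$ for the numbers of its positive and negative eigenvalues, and set $\sigma(M;V)=b^+(V)-b^-(V)$.

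We need two standard facts. First, $\sigma(M;V)$ is additive when manifolds are glued along boundary components. Second, if $M$ is closed, then
\begin{equation}\label{eq:mult}
\sigma(M;V)=\rk(V)\,\sigma(M).
\end{equation}
For smooth $M$ this follows from the index theorem. It then holds for topological $M$, because both sides are bordism invariants over $B\pi_1(M)$, and a multiple of each four-dimensional topological bordism class has a smooth representative. (Compare~\cite[Lemma 5.9]{COT}.)

\subsection{The double of a homology cobordism}
From here through Section~\ref{sec:diag} we fix $W$ as in Theorem~\ref{thm:cob}, with
\[
Y=L_1\cs\cdots\cs L_m\cs \ell\,(S^1\times S^2).
\]
We count $S^3$ as a lens space, so that we may assume $m\ge1$. The group $\Gamma=\pi_1(Y)$ is the free product of a free group of rank $\ell$ and finite cyclic groups with generators $a_1,\dots,a_m$.

Let $V$ be a local system of rank $v$ on $Y$. A $1$--cocycle on $\Gamma$ is given by an element of $V$ for each free generator and an element of $(1-a_i)V$ for each $i$. Writing $z(V)=\dim Z^1(\Gamma;V)$, we have
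\begin{equation}\label{eq:z}
z(V)=\ell v+\sum_i\rk(1-a_i),\qquad \dim H^1(Y;V)-\dim H^0(Y;V)=z(V)-v.
\end{equation}

Let $X=W\cup_{Y'}-W$. This is a homology cobordism between two copies $Y_0$ and $Y_1$ of $Y$, and the two inclusions of $Y$ induce the same map on homology. In particular, $\chi(X)=\sigma(X)=0$.

\begin{definition}
A local system $V$ on $X$ is {\it balanced} if, for each $i$, its holonomies around $a_i$ in $Y_0$ and in $Y_1$ are conjugate by an isometry. In this case $z(V)$ has the same value at the two ends.
\end{definition}

\begin{lemma}\label{lem:bminus}
Let $V$ be a balanced local system of rank $v$, and write $h^i=\dim H^i(X;V)$. Then
\[
b^-(V)=h^1-h^0+v-z(V).
\]
\end{lemma}

\begin{proof}
Attach $3$--handles to each end of $X$ so that the end becomes the disjoint union of the $L_i$. The local system extends over the handles. The added cobordisms have trivial intersection forms, twisted or not, since their second homology is carried by $Y$. Now identify the two copies of each $L_i$. As $V$ is balanced, it descends to the resulting closed manifold. Additivity and~\eqref{eq:mult} give $\sigma(X;V)=v\,\sigma(X)=0$.

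Thus the image $I$ of $H^2(X,\partial X;V)$ in $H^2(X;V)$ has dimension $2b^-(V)$. With coefficients in $V$ there is an exact sequence
\[
0\to H^0(X)\to H^0(\partial X)\to H^1(X,\partial X)\to H^1(X)\to H^1(\partial X)\to H^2(X,\partial X)\to I\to0.
\]
The two relative groups have dimensions $h^3$ and $h^2$. Since $\chi(X)=0$, we have $h^2-h^3=h^1-h^0$. Taking the alternating sum of dimensions and using~\eqref{eq:z} at both ends gives $\dim I=2(h^1-h^0)+2(v-z(V))$.
\end{proof}

\section{Connections on a simplicial complex}\label{sec:conn}

A compact topological manifold has the homotopy type of a finite complex~\cite{We}. By forming a mapping cylinder, we obtain a finite simplicial pair $(P,\partial P)$ that is homotopy equivalent to $(X,\partial X)$, where $\partial P$ is a triangulation of $Y_0\sqcup Y_1$. The dimension of $P$ may exceed four. Order its vertices, and represent the fundamental class by a relative simplicial cycle $[P]=\sum m_\sigma\sigma$.

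Choose a maximal tree in $P$ that contains maximal trees of $Y_0$ and $Y_1$. Let $c_j$ be the number of $j$--simplices not in $\partial P$, and let $e$ be the number of edges that lie in neither $\partial P$ nor the tree. The tree has $c_0+1$ edges outside $\partial P$, so $c_1=e+c_0+1$. Since $\chi(P,\partial P)=0$,
\begin{equation}\label{eq:euler}
c_3-c_4+c_5-\cdots=c_2-e-1.
\end{equation}

\subsection{A quadratic form on cochains}
Let $C^j(V)$ denote the $j$--cochains of $(P,\partial P)$ with coefficients in $V$. The value of a cochain on a simplex is taken in the fiber over its first vertex, so $C^j(V)$ inherits an inner product. Labeling the vertices of each $4$--simplex $0,\dots,4$ in order, define
\[
Q(\omega)=\frac13\sum_\sigma m_\sigma\Big(\langle\omega_{012},\omega_{034}\rangle-\langle\omega_{013},\omega_{024}\rangle+\langle\omega_{014},\omega_{023}\rangle\Big),\qquad \omega\in C^2(V).
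\]
If $\omega$ is a cocycle, its Whitney form on $\sigma$, in barycentric coordinates and in the flat trivialization based at the vertex $0$, is $2\sum_{0<i<j}\omega_{0ij}\,dx_i\wedge dx_j$. The number $Q(\omega)$ is the integral over $[P]$ of the square of this form. By the de Rham theorem for simplicial complexes, $Q$ restricts to the intersection form on cocycles.

\begin{lemma}\label{lem:index}
If $V$ is balanced and has rank $v$, then the quadratic form
\[
\widetilde Q(\omega,\xi)=Q(\omega)+2\langle d\omega,\xi\rangle
\]
on $C^2(V)\oplus C^3(V)$ has exactly $v(c_2-e)-z(V)$ negative eigenvalues.
\end{lemma}

\begin{proof}
Let $D\subset C^2(V)$ be a complement to the cocycles. On $D\oplus dD$ the form $\widetilde Q$ is nondegenerate, and it vanishes on $0\oplus dD$. Hence it has $\dim D$ negative eigenvalues there. Each pair $(\omega,\xi)$ in the $\widetilde Q$--orthogonal complement satisfies $d\omega=0$, and every cocycle $\omega$ occurs in such a pair. On that complement $\widetilde Q(\omega,\xi)=Q(\omega)$. The total number of negative eigenvalues is therefore $\dim D+b^-(V)$.

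The cohomology of $C^*(V)$ has dimension $h^1$ in degree $3$, has dimension $h^0$ in degree $4$, and vanishes in higher degrees. It follows that
\[
\dim D=v(c_3-c_4+c_5-\cdots)-h^1+h^0.
\]
Now apply~\eqref{eq:euler} and Lemma~\ref{lem:bminus}.
\end{proof}

\subsection{Connections and curvature}
Let $G=U(r)$, and give its Lie algebra $\frg$ the inner product $-\tr(\xi\eta)$. Fix a component $B$ of $\mathrm{Hom}(\Gamma,G)$. It is the product of $G^\ell$ with one conjugacy class for each $a_i$. Thus $B$ is a closed connected manifold, it contains a diagonal representation, and its tangent space at any point is $Z^1(\Gamma;\frg)$.

A {\it connection} $A$ assigns an element $A_{ij}\in G$ to each oriented edge of $P$, with $A_{ji}=A_{ij}^{-1}$. For a triangle with vertices $i<j<k$, set
\[
g_{ijk}=A_{ij}A_{jk}A_{ki},\qquad F_{ijk}=\tfrac12\big(g_{ijk}-g_{ijk}^{-1}\big)\in\frg.
\]
The connection is {\it flat} on a subcomplex if $g_{ijk}=1$ for all triangles of that subcomplex. On a connected complex, a flat connection that equals $1$ on a given maximal tree is the same as a representation of the fundamental group.

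\begin{definition}
Let $\cala$ be the set of connections that equal $1$ on our tree, are flat on $\partial P$, and restrict to elements of $B$ on both $Y_0$ and $Y_1$. Let $Z\subset\cala$ be the set of those that are flat on $P$.
\end{definition}

We have $\cala=B\times B\times G^e$, and we write $\pi\co\cala\to B$ for restriction to $Y_0$. The set $Z$ is compact. It consists of the representations of $\pi_1(X)$ whose restrictions to both ends lie in $B$. To prove Theorem~\ref{thm:cob}, it is enough to show that $\pi(Z)=B$.

Write $C^j=\frg^{c_j}$. The curvature is a smooth map $F\co\cala\to C^2$, and in a neighborhood of $Z$ it vanishes only on $Z$. For any $A\in\cala$, define $d_A\co C^2\to C^3$ by
\[
(d_A\omega)_{ijkl}=A_{ij}\,\omega_{jkl}\,A_{ij}^{-1}-\omega_{ikl}+\omega_{ijl}-\omega_{ijk},\qquad i<j<k<l.
\]
For $A\in Z$, this is the coboundary map of the adjoint local system $\frg_A$. That local system is balanced, and $z(\frg_A)=\dim B$.

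\begin{lemma}\label{lem:curv}
There are a neighborhood of $Z$ in $\cala$ and a constant $c$ such that, on this neighborhood,
\[
|d_AF(A)|\le c\,|F(A)|^2\qquad\text{and}\qquad |Q(F(A))|\le c\,|F(A)|^3.
\]
\end{lemma}

\begin{proof}
See Appendix~\ref{app:cw}.
\end{proof}

\section{Counting flat connections}\label{sec:count}

The group $G$ acts by conjugation on $\cala$ and on each $C^j$, and the constructions of the last section are equivariant.

\begin{proposition}\label{prop:bundle}
There are an invariant open neighborhood $\calu$ of $Z$ and a smooth invariant subbundle $\caln\subset\calu\times C^2$ with the following properties.
\begin{enumerate}
\item The quotient bundle $E=C^2/\caln$ has rank $\dim B+e\dim G$.
\item If $\omega\in\caln_A$, $d_A\omega=0$, and $Q(\omega)=0$, then $\omega=0$.
\item The section $f$ of $E$ induced by $F$ has zero set $Z$.
\end{enumerate}
\end{proposition}

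\begin{proof}
For $A\in\cala$, let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the form $\widetilde Q_A(\omega,\xi)=Q(\omega)+2\langle d_A\omega,\xi\rangle$ on $C^2\oplus C^3$. Put $k=(c_2-e)\dim G-\dim B$. By Lemma~\ref{lem:index}, $\lambda_k<0\le\lambda_{k+1}$ at every point of $Z$. So on an invariant neighborhood $\calu$ of $Z$ we have $\lambda_k<0$ and $\lambda_k<\lambda_{k+1}$. There the first $k$ eigenvalues determine a smooth invariant subbundle of rank $k$, on which $\widetilde Q_A$ is negative definite.

Since $\widetilde Q_A$ vanishes on $0\oplus C^3$, this subbundle projects injectively to $C^2$. Let $\caln$ be its image. Then (1) holds. If $\omega$ is as in (2), then $\widetilde Q_A(\omega,\xi)=0$ for every $\xi$, and so $\omega=0$.

We claim that (3) holds after shrinking $\calu$. If not, there is a sequence $A_n\notin Z$, converging to some $A\in Z$, with $0\ne F(A_n)\in\caln_{A_n}$. A subsequence of $F(A_n)/|F(A_n)|$ converges to a unit vector $\omega\in\caln_A$. Lemma~\ref{lem:curv} gives $d_A\omega=0$ and $Q(\omega)=0$, contradicting (2).
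\end{proof}

For $\beta\in B$, the fiber $\calu_\beta=\calu\cap\pi^{-1}(\beta)$ is an open subset of $B\times G^e$. Its dimension is the rank of $E$, and the zero set of $f$ on it is compact.

\begin{definition}
The {\it degree} $\deg(\beta)\in\Z/2$ is the number of zeros of a transverse section of $E$ over $\calu_\beta$ that agrees with $f$ outside a compact set.
\end{definition}

The usual cobordism argument shows that this is well-defined. It also shows that $\deg(\beta)$ is independent of $\beta$. Indeed, given a smooth path $\beta_s$ in $B$, the fibers $\calu_{\beta_s}$ form an open subset of $[0,1]\times B\times G^e$ on which $f$ has compact zero set. If $\beta\notin\pi(Z)$, then $f$ has no zeros on $\calu_\beta$ and the degree is $0$.

\section{The case of a diagonal representation}\label{sec:diag}

In view of the preceding paragraph, the next result implies that $\pi(Z)=B$. It therefore completes the proof of Theorem~\ref{thm:cob}.

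\begin{theorem}\label{thm:diag}
If $\beta\in B$ is diagonal, then $\deg(\beta)=1$.
\end{theorem}

Let $\Lambda\cong(\Z/2)^r$ be the group of diagonal matrices with entries $\pm1$. It acts on $\calu_\beta$ and on $E$, and $f$ is equivariant. A connection is fixed by $\Lambda$ exactly when all the $A_{ij}$ are diagonal. Since $H_1(Y_0)\cong H_1(X)$, the representation $\beta$ has a unique diagonal extension to $\pi_1(X)$, and this extension restricts to $\beta$ on $Y_1$. Hence $f$ has exactly one fixed zero in $\calu_\beta$. We call it $A_0$.

\subsection{The fixed zero}
The adjoint local system of $A_0$ is the orthogonal sum of the diagonal part $\frt$ and, for $a<b$, the two-dimensional parts $\frg_{ab}$ supported in the entries $(a,b)$ and $(b,a)$. These summands are balanced, and $\Lambda$ acts on them by distinct characters.

Let $V$ be one of the summands, of rank $v$. The corresponding isotypic part of $T_{A_0}\calu_\beta=Z^1(\Gamma;\frg)\oplus\frg^e$ has dimension $z(V)+ev$. The form $\widetilde Q_{A_0}$ respects the decomposition, so by Lemma~\ref{lem:index} the corresponding part of $E_{A_0}$ has the same dimension. Thus
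\begin{equation}\label{eq:iso}
T_{A_0}\calu_\beta\cong E_{A_0}\quad\text{as $\Lambda$--modules.}
\end{equation}

Next we check that the derivative $Df$ at $A_0$ is injective on invariant vectors. Such a vector is a $\frt$--valued $1$--cochain $\alpha$ on $P$ that vanishes on the tree and on $Y_0$, and is a cocycle on $Y_1$. The derivative of $F$ in this direction is the ordinary coboundary $d\alpha$. This is a relative cocycle whose class maps to zero in $H^2(X;\frt)$, so $Q(d\alpha)=0$. If $Df(\alpha)=0$, then $d\alpha=0$ by Proposition~\ref{prop:bundle}(2). The class of $\alpha$ restricts to zero on $Y_0$, so it is zero in $H^1(X;\frt)$. A coboundary that vanishes on a maximal tree is zero, and so $\alpha=0$.

By~\eqref{eq:iso}, there is now an equivariant isomorphism $L\co T_{A_0}\calu_\beta\to E_{A_0}$ that agrees with $Df$ on invariant vectors. Choose an equivariant chart at $A_0$ and an equivariant trivialization of $E$ over it. Replace $f$ by $f'=f+\psi\cdot(L-Df)$, where $\psi$ is an invariant bump function supported in the chart and equal to $1$ near $A_0$. This does not change the section on the fixed set, and $A_0$ is a transverse zero of $f'$.

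\subsection{The remaining zeros}
The other zeros of $f'$ form a compact invariant set $Z'$, contained in the complement $\calu'\subset\calu_\beta$ of the fixed set. We must show that they contribute $0$ to the degree. This is a standard localization argument in Borel cohomology, with coefficients in $\F_2$.

Let $t=\dim\calu_\beta$, and let $u\in H^t_\Lambda(\calu',\calu'\setminus Z')$ be the pullback by $f'$ of the Thom class of $E$. Integration over $\calu'$ is an $H^*(B\Lambda)$--linear map
\[
\textstyle\int\co H^*_\Lambda(\calu',\calu'\setminus Z')\to H^{*-t}(B\Lambda),
\]
and the contribution of $Z'$ is $\int u\in H^0(B\Lambda)=\F_2$.

The off-diagonal entries of the matrices $A_{ij}$ define a nowhere zero equivariant map from $\calu'$ to a representation of $\Lambda$ with no trivial summand. The Euler class $w$ of this representation is a product of nonzero linear forms in the polynomial ring $H^*(B\Lambda)$, so $w\ne0$. The nowhere zero map shows that $w$ pulls back to zero in $H^*_\Lambda(\calu')$. Hence $w\int u=\int wu=0$, and so $\int u=0$. This proves Theorem~\ref{thm:diag}.

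\section{Torus knots}\label{sec:torus}

Let $K=T(p,q)$; after taking mirror images we may assume that $2\le p<q$. The exterior of $K$ is Seifert fibered. Its regular fiber $h$ is central in the knot group and has slope $pq$ on the boundary. By~\cite{Mo}, the surgered manifold $Y=S^3_{pq}(K)$ is a connected sum of two lens spaces. We have
\[
\pi_1(Y)=\pi_1(S^3\setminus K)/\langle h\rangle=\langle x,y\mid x^p,\ y^q\rangle,
\]
where the generators can be chosen so that $xy$ is a meridian.

A locally flat concordance $C$ from $K$ to $J$ has a normal bundle~\cite[Section 9.3]{FQ}. Its exterior $E_C$ is a homology cobordism between the two knot exteriors, and it is a product along the boundary tori, matching their meridians and longitudes. Filling along the slope $pq$ gives a homology cobordism $W$ from $Y$ to $S^3_{pq}(J)$. The meridians of $K$ and $J$ are conjugate in $\pi_1(W)$.

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
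It is enough to extend an irreducible representation $\rho$, and then $\rho(h)$ is a scalar. Since $h$ has infinite order in $H_1(E_C)\cong\Z$, there is a character $\chi\co\pi_1(E_C)\to U(1)$ with $\chi(h)=\rho(h)$. The representation $\chi^{-1}\rho$ descends to $\pi_1(Y)$. Extend it over $W$ by Theorem~\ref{thm:cob}, restrict to $E_C$, and multiply by $\chi$.

The knot group is residually finite, so each of its nontrivial elements survives in some unitary representation. This gives the injectivity.
\end{proof}

\subsection{Reflections}
We call a matrix $R$ a {\it reflection} if $R-1$ has rank one.

\begin{lemma}\label{lem:refl}
If $1\le p\le q$, there exist $M_1,M_2\in U(p)$ with $M_1^p=M_2^q=1$ and $M_1M_2=\theta R$, where $R$ is a reflection and $\theta\in U(1)$ has infinite order.
\end{lemma}

\begin{proof}
Choose any $\theta\in U(1)$ of infinite order. The roots of $t^p-\theta^p$ are not roots of unity, and they divide the circle into $p$ open arcs of length $2\pi/p\ge2\pi/q$. So we can choose a $q$th root of unity $\zeta_j$ in each arc. Let $S_1$ and $S_2$ be the companion matrices of $t^p-\theta^p$ and $\prod_j(t-\zeta_j)$. They differ only in the last column, so $R=S_1^{-1}S_2$ is a reflection.

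By a theorem of Beukers-Heckman~\cite[Corollary 4.7]{BH}, if the roots of two monic polynomials of the same degree strictly interlace on the unit circle, then their companion matrices preserve a common positive definite Hermitian form. After a change of basis, $S_1$ and $S_2$ are therefore unitary. Take $M_1=\theta S_1^{-1}$ and $M_2=S_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define a representation of $\pi_1(Y)$ by $x\mapsto M_1$ and $y\mapsto M_2$. Extend it over $W$ and restrict it to $S^3_{pq}(J)$. Each conjugate of the meridian of $J$ is sent to a conjugate of $\theta R$, and so acts as $\theta$ on a hyperplane in $\C^p$.

Suppose that fewer than $p$ of these conjugates generate the group of $J$. Their hyperplanes have a line in common. The group $\pi_1(S^3_{pq}(J))$ acts on this line by a character that takes the meridian to $\theta$. This is impossible, since $H_1(S^3_{pq}(J))$ is finite.
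\end{proof}

\subsection{The crossing number}

\begin{proof}[Proof of Corollary~\ref{cor:min}]
The knot $K$ is the closure of a $p$--strand braid with $q(p-1)$ crossings. The claims about bridge index and braid index thus follow from Theorem~\ref{thm:main}.

The polynomial $\Delta_K$ is a product of distinct symmetric irreducible factors. By the Fox-Milnor condition it divides $\Delta_J$, and so $2g(J)\ge(p-1)(q-1)$. Consider a diagram of $J$ with $c$ crossings and $s$ Seifert circles. By~\cite{Ya}, $s$ is at least the braid index of $J$, so $s\ge p$. Seifert's algorithm now gives $c\ge2g(J)+s-1\ge q(p-1)$.
\end{proof}

\section{Links and cables}\label{sec:links}

The $S^1\times S^2$ summands in Theorem~\ref{thm:cob} allow the same argument to be applied to torus links.

\begin{theorem}
Let $1\le p\le q$ be relatively prime. If a link $J$ is topologically concordant to the torus link $T(np,nq)$, then its group cannot be generated by fewer than $np$ meridians.
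\end{theorem}

\begin{proof}
The exterior of $T(np,nq)$ is Seifert fibered over a sphere with $n$ holes and two cone points, of orders $p$ and $q$. Filling each boundary component along the fiber gives a connected sum $Y$ of two lens spaces and $n-1$ copies of $S^1\times S^2$~\cite{He}. Its group is that of the base orbifold,
\[
\pi_1(Y)=\langle x,y,\mu_1,\dots,\mu_n\mid x^p,\ y^q,\ \mu_1\cdots\mu_n=xy\rangle,
\]
where the $\mu_i$ are meridians. Filling the exterior of the concordance gives a homology cobordism $W$ starting at $Y$.

Let $x$ and $y$ act on each summand of $(\C^p)^n$ by $M_1$ and $M_2$. Let $R_i$ act by $R$ on the $i$th summand and trivially on the others. Sending $\mu_1$ to $\theta R_1$, and $\mu_i$ to $R_i$ for $i>1$, defines a unitary representation of $\pi_1(Y)$. It extends over $W$.

A generating set of meridians for $J$ contains at least one from each component. If it had fewer than $np$ elements, we would find as before an invariant line for the group of the other end of $W$, on which the first meridian acts by $\theta$ and the others act by $1$. But the sum of the meridians is torsion in $H_1(W)$, and hence in the homology of that end. This is a contradiction.
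\end{proof}

Our method does not give the corresponding result for iterated torus knots. We used that the entire knot exterior has a single fiber slope, and this fails for a cable of a nontrivial knot.

\smallskip
\noindent{\bf Question.} Does every iterated torus knot minimize the bridge index in its topological concordance class? For smooth concordance, Hom-Lidman-Park~\cite{HLP} prove this for algebraic knots and for iterated cables of torus knots other than the trefoil, and they expect it to hold in the remaining cases.

\appendix

\section{Curvature estimates}\label{app:cw}

We prove Lemma~\ref{lem:curv}. Near $Z$ we have $g_{ijk}=1+F_{ijk}+O(|F|^2)$. For a tetrahedron with vertices $i<j<k<l$,
\[
A_{ij}\,g_{jkl}\,A_{ij}^{-1}=g_{ijk}\,g_{ikl}\,g_{ijl}^{-1}.
\]
Comparing the terms of first order gives $d_AF=O(|F|^2)$.

For the second estimate we turn $A$ into a vector bundle, by a construction familiar from the theory of almost flat bundles~\cite{CGM}. Let $x_i$ be the barycentric coordinates on $P$, and put
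\[
\phi_i=x_i\Big/\Big(\sum_jx_j^2\Big)^{1/2},\qquad y_i=\phi_i^2.
\]
These functions are smooth on each closed simplex, and $x\mapsto y$ maps each simplex to itself with degree one.

Consider the Hermitian block matrix $H_A(x)=(\phi_i\phi_jA_{ij})$, whose rows and columns are indexed by the vertices of $P$. Here $A_{ii}=1$, and the block is zero if $i$ and $j$ are distinct and not adjacent. On a simplex where $A$ is flat, $H_A$ is conjugate by a constant unitary matrix to the rank $r$ projection $\phi\phi^*$, where $\phi$ is the column of scalar blocks $\phi_i$. So for $A$ near $Z$, exactly $r$ eigenvalues of $H_A(x)$ are near $1$ and the rest are near $0$. Let $\Pi_A$ be the spectral projection for the former. Its image is a subbundle of a trivial bundle over $P$, and it inherits a unitary connection on each simplex. These connections agree on common faces. Let $\Omega_A$ be their curvature, and set
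\[
\kappa(A)=\int_{[P]}\tr(\Omega_A\wedge\Omega_A).
\]

We first show that $\kappa$ vanishes near $Z$. Since $\phi^*d\phi=0$, the form $\Omega_A$ is zero on each simplex where $A$ is flat. In particular it is zero on $\partial P$ for all $A$ under consideration, and $\kappa=0$ on $Z$. A smooth path $A_s$ gives a bundle over $P\times[0,1]$ with curvature of the form $\Omega_s+ds\wedge\gamma_s$. The trace of its square is closed, which gives
\[
\frac{\partial}{\partial s}\tr(\Omega_s\wedge\Omega_s)=2\,d\tr(\gamma_s\wedge\Omega_s).
\]
The boundary of $[P]$ lies in $\partial P$, where $\Omega_s=0$. By Stokes' theorem, $\kappa$ is locally constant. It therefore vanishes on a neighborhood of $Z$.

We next expand $\kappa$ in terms of $F$. Fix a $4$--simplex, with vertices $0,\dots,4$, and write $\approx$ for equality up to terms that are $O(|F|^2)$ together with their derivatives in $x$. Conjugating $H_A$ by the constant block diagonal matrix with entries $A_{0i}$ replaces $A_{ij}$ by
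\[
A_{0i}A_{ij}A_{j0}\approx1+\epsilon_{ij}.
\]
Here $\epsilon_{ij}=F_{0ij}=-\epsilon_{ji}$ for $0<i<j$, and the other $\epsilon_{ij}$ are zero. Thus $H_A\approx\phi\phi^*+H'$, where $H'=(\phi_i\phi_j\epsilon_{ij})$. Antisymmetry gives $\phi^*H'\phi=0$. The first order formula for a spectral projection then gives
\[
\Pi_A\phi\approx\phi+(1-\phi\phi^*)H'\phi=\phi+H'\phi.
\]
The $i$th block of the right side is $\phi_i(1+\sum_jy_j\epsilon_{ij})$. The $\epsilon_{ij}$ are skew-Hermitian, so this is a unitary frame $\Phi$ for the image of $\Pi_A$ to first order. In this frame,
\[
\Phi^*d\Phi\approx\sum_{i,j}y_i\,\epsilon_{ij}\,dy_j,\qquad \Omega_A\approx2\sum_{0<i<j}F_{0ij}\,dy_i\wedge dy_j.
\]
The integral of $dy_1\wedge\cdots\wedge dy_4$ over the simplex is $1/24$. Summing over $[P]$, we obtain
\[
0=\kappa(A)=-Q(F(A))+O(|F(A)|^3),
\]
which is the second estimate.

\section{$T(4,5)$ example}\label{app:ex}

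The proof of Theorem~\ref{thm:main} only requires that $\theta^{pq}\ne1$. For $T(4,5)$ we may take $\theta=e^{2\pi i/8}$, for which $\theta^{20}=-1$. Measured in full turns, the roots of $t^4+1$ lie at $1/8$, $3/8$, $5/8$, and $7/8$. They interlace with the fifth roots of unity at $0$, $1/5$, $2/5$, and $4/5$. If $\eta=e^{6\pi i/5}$ is the omitted fifth root, the matrices of Lemma~\ref{lem:refl}, before the change of basis, are
\[
S_1=\begin{pmatrix}0&0&0&-1\\1&0&0&0\\0&1&0&0\\0&0&1&0\end{pmatrix},\qquad
S_2=\begin{pmatrix}0&0&0&-\eta^4\\1&0&0&-\eta^3\\0&1&0&-\eta^2\\0&0&1&-\eta\end{pmatrix},\qquad
R=\begin{pmatrix}1&0&0&-\eta^3\\0&1&0&-\eta^2\\0&0&1&-\eta\\0&0&0&\eta^4\end{pmatrix}.
\]
For any knot $J$ as in Example~\ref{ex:45}, the group $\pi_1(S^3_{20}(J))$ has a representation on $\C^4$ that takes a meridian to $\theta R$. Three generating meridians would share an eigenvector with eigenvalue $\theta$, and this would force $\theta^{20}=1$.

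\end{document}
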